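\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathsf L}
\newcommand{\m}{\mathfrak m}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\eul}{eul}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\dist}{dist}
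\DeclareMathOperator{\vol}{vol}

\title[Non-archimedean quantization of positive Lagrangians]{Non-archimedean quantization of positive Lagrangians in Calabi-Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Solomon's Riemannian metric on an exact isotopy class of positive Lagrangians in a compact almost Calabi-Yau surface induces a non-degenerate path metric. We assume no bound on the phase and no rationality of the K\"ahler class. We also prove that a special Lagrangian in such a class is a global minimizer of Solomon's functional.

The proofs quantize a Lagrangian by its Floer cohomology, over the Novikov ring, with a generic twisted complex. The twisted complex is built from Donaldson divisors for the real part of the holomorphic volume form, which we show can be made Lagrangian. Almost all of its negative intersections with a positive Lagrangian cancel at small energy. As a result, the speed of the quantization is controlled by the real part of the holomorphic volume form alone.
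\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a compact connected almost Calabi-Yau manifold of complex dimension $n$. Thus $X$ carries a K\"ahler form $\omega$, which need not be Ricci-flat, and a holomorphic volume form $\Omega$. Lagrangians will always be closed, embedded and oriented. A Lagrangian $\Gamma$ is \emph{positive} if $\re\Omega>0$ on $\Gamma$, and \emph{$\epsilon$-positive} if $\re\Omega>\epsilon|\im\Omega|$ on $\Gamma$.

A \emph{Hamiltonian path} $\gamma=(\Gamma_t,h_t)_{t\in[0,1]}$ consists of the images $\Gamma_t$ of a connected Lagrangian under the flow of a time-dependent Hamiltonian $H_t$, together with the functions $h_t=H_t|_{\Gamma_t}$. Our sign convention is $i_{X_H}\omega=dH$. Let $\OO$ be an equivalence class of positive Lagrangians under Hamiltonian paths of positive Lagrangians. In Solomon's Riemannian metric $G$ on $\OO$, a path has length
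\[
\ell(\gamma)=\int_0^1\Big(\int_{\Gamma_t}h_t^2\,\re\Omega\Big)^{1/2}dt,
\]
where $h_t$ is normalized by $\int_{\Gamma_t}h_t\re\Omega=0$. The curvature of $G$ is non-positive~\cite{So14}. Since $G$ is only a weak Riemannian metric, distinct points of $\OO$ could be joined by arbitrarily short paths. Solomon and Yavetz~\cite{SYa} pose the question of whether this happens. They exclude it for paths that remain $\epsilon$-positive for a fixed $\epsilon$, provided the relative K\"ahler class is proportional to a rational class. We answer the question for all surfaces.

\begin{tm}\label{tm:pm}
If $n=2$, the path metric induced by $G$ on $\OO$ is non-degenerate.
\end{tm}

The theorem follows from an estimate in which only the phases of the endpoints appear.

\begin{tm}\label{tm:est}
Let $n=2$. There is a constant $C$ depending only on $(X,\omega,\Omega)$ with the following property. Let $0<\epsilon\le1$ and let $(\Gamma_t,h_t)$ be a Hamiltonian path of positive Lagrangians such that $\Gamma_0$ and $\Gamma_1$ are $\epsilon$-positive. Then for every $2$-form $\lambda$ on $X$,
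\[
\Big|\int_{\Gamma_1}\lambda-\int_{\Gamma_0}\lambda\Big|\le\frac C\epsilon\,\|\lambda\|_{C^2}\int_0^1\!\!\int_{\Gamma_t}|h_t|\,\re\Omega\,dt.
\]
\end{tm}

If every $\Gamma_t$ were $\epsilon$-positive, this would follow by integration by parts. In general, $\re\Omega$ gives no control over the area of the intermediate Lagrangians. The factor $1/\epsilon$ is optimal. To see this, take $X=\C^2/2\pi\Z[\ii]^2$, the path $\Gamma_t=\{y_1=t\cos kx_1,\ y_2=0\}$, and $\lambda=\cos y_1\,dx_1\wedge dx_2$, and let $k\to\infty$.

Our method also applies to the variational theory of special Lagrangians. For a $2$-form $\alpha$, write
\[
\CC_\alpha(\gamma)=\int_0^1\!\!\int_{\Gamma_t}h_t\,\alpha\,dt.
\]
For $\alpha=\im(e^{-\ii\theta_0}\Omega)$ this is Solomon's functional~\cite{So13}. Its critical points are the special Lagrangians of phase $\theta_0$, and it is convex along geodesics. We prove that these critical points are global minima, without using geodesics.

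\begin{tm}\label{tm:min}
Let $n=2$, let $\Gamma_0$ be a connected special Lagrangian of phase $\theta_0$, and let $\alpha=\im(e^{-\ii\theta_0}\Omega)$. Let $\gamma$ be any Hamiltonian path from $\Gamma_0$ to a Lagrangian $\Gamma_1$ whose phase $\theta$, continued along $\gamma$, satisfies $|\theta-\theta_0|\le\pi$. Then
\[
\CC_\alpha(\gamma)\ge0.
\]
In particular, if $\Gamma_0\in\OO$, then $\CC_\alpha$ is a single-valued function of $\Gamma_1\in\OO$, and its global minima are exactly the special Lagrangians in $\OO$.
\end{tm}

The main ingredient in the proofs is a non-archimedean quantization. We construct a twisted complex $\mathbb T$ in the Fukaya category whose underlying current approximates $N\re\Omega$ for a large number $N$. Let $\Lambda_0$ be the Novikov ring and $\Lambda$ its fraction field. To a positive Lagrangian $\Gamma$ we assign the lattice
\[
HF^1(\mathbb T,\Gamma;\Lambda_0)/\text{torsion}\subset HF^1(\mathbb T,\Gamma;\Lambda).
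\]
Continuation maps identify the vector spaces on the right along a path. Theorem~\ref{tm:quant} implies that when $h_t$ has a fixed sign, the lattice moves with speed asymptotic to $N\int|h_t|\re\Omega$. The point is that, although $\mathbb T$ meets $\Gamma$ with both signs, almost all negative intersections cancel at negligible energy. The components of $\mathbb T$ come from the following approximation theorem, a special case of Theorem~\ref{tm:approx2}.

\begin{tm}\label{tm:approx1}
Let $n=2$ and suppose $[\re\Omega]$ is integral. For all large $k$ there is a Lagrangian $T_k\subset X$ with phase $O(k^{-1/2})$, such that $\frac1k[T_k]\to\re\Omega$ as currents.
\end{tm}

We do not settle the question for $n\ge3$. In dimension two, $\re\Omega$ is a symplectic form, graded Lagrangians are unobstructed, and special Lagrangian planes of equal phase meet only in degree one. The proofs use all three facts.

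\subsection{Context}
Besides~\cite{SYa}, non-degeneracy was established by Solomon-Yuval~\cite{SYu} for $O_n$-invariant spheres in Milnor fibers. Chen~\cite{Che} proved the analogous statement for the Mabuchi metric, and Chu-Collins-Lee~\cite{CCL} proved the mirror statement for almost calibrated $(1,1)$-forms of hypercritical phase. These three works rely on the construction of geodesics. Li~\cite[Proposition~3.40]{Li} proved that exact special Lagrangians minimize Solomon's functional in any dimension, conditionally on automatic transversality and a positivity condition for moduli spaces of holomorphic curves. Theorem~\ref{tm:min} requires no such conditions.

The quantization of~\cite{SYa} takes values in a vector space and is linear in the Bohr-Sommerfeld cycle. Its derivative involves all of $\Omega$, which is why the bound on the phase is needed there. Ours is closer to the quantization of K\"ahler potentials by norms on spaces of sections, which recovers the Mabuchi distance by work of Chen-Sun~\cite{CS} and Berndtsson~\cite{Ber}. The view of a Lagrangian as a non-archimedean metric on an object of the Fukaya category is due to Haiden-Katzarkov-Kontsevich-Pandit~\cite{HKKP}. Our cancellation result is also suggested by Joyce's conjecture that positive Lagrangians form an abelian category, for which see Kapota-Solomon~\cite{KaS}.

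Several techniques are borrowed. Testing against a generic object with as little cohomology as possible follows Faltings' criterion for semistability on curves~\cite{Fa}. Theorem~\ref{tm:approx1} starts from Donaldson's approximately holomorphic divisors~\cite{Don}, and Lemma~\ref{lm:model} adapts his proof of the Lefschetz theorem for them. Averaging intersection numbers over a finite-dimensional Hamiltonian family is the tomograph method of \c Cineli-Ginzburg-G\"urel~\cite{CGG}. The linear algebra of bars is that of Usher-Zhang~\cite{UZ}.

\subsection{Outline}
Section~\ref{sec:floer} sets up Floer complexes over the Novikov ring and computes the determinant of a continuation map. Section~\ref{sec:approx} makes Donaldson divisors Lagrangian and studies their random translates. In Section~\ref{sec:quant} we assemble the translates into a twisted complex and prove the cancellation by Hall's marriage theorem. Section~\ref{sec:pfs} contains the proofs of the main theorems. To bound the displacement of the lattice from below, we degenerate the twisted complex to a direct sum and use semicontinuity.

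\section{Floer complexes}\label{sec:floer}
From now on $n=2$. So $X$ is a torus or a K3 surface, $b^+(X)=3$ and $b^-(X)\ge3$.

\subsection{Rotations and gradings}\label{ss:rot}
Two $2$-forms are called \emph{orthogonal} if their wedge product vanishes. A \emph{rotation} is an almost complex structure $I$ such that $\omega(I\cdot,I\cdot)=-\omega$. Equivalently, $\omega=\re\Xi$ for a form $\Xi$ of type $(2,0)$ with respect to $I$. Thus $I$-complex lines are Lagrangian. A $2$-form $\beta$ is \emph{$I$-positive} if $\beta(\cdot,I\cdot)$ is a Riemannian metric.

Three mutually orthogonal $2$-forms with positive squares are, after rescaling, a hyperk\"ahler triple on each tangent space. So if $\omega,\beta,\zeta$ are such forms, there is a unique rotation $I$ for which $\beta$ is $I$-positive and the $I$-invariant forms are those orthogonal to $\omega$ and $\zeta$. Moreover, a rotation $I$ and an $I$-positive form $\beta$ determine an $\omega$-compatible almost complex structure with a $(2,0)$-form $\Theta$, such that $\re\Theta=\beta$ and $\Theta$ is real on $I$-complex lines. If $\beta+\ii\zeta=c\Omega$ for a constant $c$, then $\Theta=c\Omega$.

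A \emph{grading} of a Lagrangian $K$ is a function $\theta_K:K\to\R$ with $e^{-\ii\theta_K}\Theta|_K>0$. At a transverse point $x\in K\cap K'$, choose unitary coordinates in which $T_xK=\R^2$ and $T_xK'=e^{\ii\phi_1}\R\times e^{\ii\phi_2}\R$ with $\phi_1,\phi_2\in(0,\pi)$. The degree and the intersection sign of $x$ are
\begin{equation}\label{eq:deg}
\deg x=\frac{\phi_1+\phi_2+\theta_K(x)-\theta_{K'}(x)}\pi,\qquad\sign x=(-1)^{\deg x-1}.
\end{equation}
Distinct $I$-complex lines, graded by $0$, meet in degree $1$. By the \emph{angle} between two planes we mean the least angle between a line in one and a line in the other.

The rest of this section applies equally to a symplectic form close to $\omega$, with gradings defined by a form close to $\Theta$.

\subsection{Complexes over the Novikov ring}
Let $\K$ be a field of characteristic two. Let $\Lambda$ be the field of series $\sum c_jq^{a_j}$ with $c_j\in\K$ and real exponents $a_j\to\infty$. Let $\val$ denote the least exponent, and let $\Lambda_0=\{\val\ge0\}$. A \emph{complex} will mean a free cochain complex of finite rank over $\Lambda_0$.

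By the Smith normal form, a complex $F$ is a direct sum of copies of $\Lambda_0$ and of \emph{bars} $q^l:\Lambda_0\to\Lambda_0$ of \emph{length} $l\ge0$; see~\cite{UZ}. Let $l_{i,1}\ge l_{i,2}\ge\cdots$ be the lengths of the bars from degree $i$ to degree $i+1$, padded with zeros, and let $l_i$ be their sum. The least valuation $v_R(F)$ of an $R\times R$ minor of the differential is the total length of the $R$ shortest bars. The same holds in each degree separately.

\begin{df}
Let $\DD\subset\Z$ and $e\ge0$. A complex $F$ is \emph{$e$-concentrated in $\DD$} if $F=S\oplus F'$, where $S$ is a sum of bars of total length at most $e$, and $F'$ has total rank at most $e$ in degrees outside $\DD$. If $\DD=\{1\}$, we call $F$ \emph{$e$-pure}.
\end{df}

For $M>0$, let $\LL_M(F)$ be the total length of the cohomology of $F\otimes\Lambda_0/q^M$, where $\Lambda_0/q^l$ has length $l$. It is subadditive in exact triangles. A summand $\Lambda_0$ contributes $M$, and a bar of length $l$ contributes $2\min(l,M)$. Hence
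\begin{equation}\label{eq:LM}
\LL_M(F)=M\rk F-2\max_{R\ge0}\big(RM-v_R(F)\big).
\end{equation}

An \emph{$M$-equivalence} from $F$ to $\tilde F$ is a chain map $\kappa:F\otimes\Lambda\to\tilde F\otimes\Lambda$ for which there is a chain map $\kappa'$ in the opposite direction, such that $q^M\kappa$ and $q^M\kappa'$ are defined over $\Lambda_0$ and both of their composites are homotopic to $q^{2M}$ over $\Lambda_0$. In suitable bases of the lattices $H^i(F)/\text{torsion}$ and $H^i(\tilde F)/\text{torsion}$, the map $H^i(\kappa)$ is diagonal with entries $q^w$, $|w|\le M$. Denote the exponents for $i=1$ by $w_j$, and define the \emph{expansion} of $\kappa$ by
\[
\ex(\kappa)=\sum_j\max(-w_j,0).
\]
Then $-\ex(\kappa)$ is the least valuation of a minor of $H^1(\kappa)$, the empty minor included. So $\ex$ is subadditive under composition.

Let $\chi(\kappa)$ be the valuation of the isomorphism induced by $\kappa$ on determinant lines, computed with respect to $\Lambda_0$-bases of $F$ and $\tilde F$. It is additive under composition. It is also additive over the graded pieces of a filtration by subcomplexes spanned by basis elements, if $\kappa$ induces quasi-isomorphisms on these pieces. When $\kappa$ is invertible, $\chi(\kappa)=\sum(-1)^i\val\det\kappa^i$. In general, the decomposition into bars gives
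\begin{equation}\label{eq:chi}
\chi(\kappa)=\sum_i(-1)^i\big(\val\det H^i(\kappa)+l_i-\tilde l_i\big).
\end{equation}
We write $\eul F=\sum(-1)^i\rk F^i$.

\begin{lm}\label{lm:alg}
Let $\kappa$ be an $M$-equivalence from $F$ to $\tilde F$, and let $E=(1+M)e$. The following hold with absolute implied constants.
\begin{enumerate}
\item $|\chi(\kappa)|\le3M(\rk F+\rk\tilde F)$.
\item If $F$ and $\tilde F$ are $e$-pure, then $\chi(\kappa)=-\sum_jw_j+O(E)$.
\item If $F$ is $e$-concentrated in $\emptyset$ and $\tilde F$ is $e$-concentrated in $\{1,2\}$, then $\chi(\kappa)\ge-O(E)$.
\item If $F$ and $\tilde F$ are $e$-pure, then
\[
\LL_M\big(\cone(q^M\kappa)\big)=-2M\eul F-2\ex(\kappa)+O(E).
\]
\end{enumerate}
\end{lm}
\begin{proof}
Let $P,\tilde P$ be the torsion submodules of $H^{i+1}(F),H^{i+1}(\tilde F)$. Then $q^{2M}P$ is a subquotient of $\tilde P$, and vice versa. So $|l_{i,p}-\tilde l_{i,p}|\le2M$ for all $p$. Together with~\eqref{eq:chi}, this gives~(a).

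Suppose $F=S\oplus F'$ is $e$-concentrated in $\DD$. At most $e$ bars of $F'$ have an end in a degree outside $\DD$. Therefore
\[
\sum_{\{i,i+1\}\not\subset\DD}\max(l_i-\tilde l_i,0)\le e+2Me,\qquad\sum_{i\notin\DD}|\val\det H^i(\kappa)|\le Me.
\]
Apply this to both $F$ and $\tilde F$. In case~(b), all terms of~\eqref{eq:chi} other than $-\val\det H^1(\kappa)$ add up to $O(E)$. In case~(c), all terms other than $\tilde l_1-l_1$ add up to $O(E)$, and $\tilde l_1-l_1\ge-O(E)$.

For~(d), write $F=V\oplus W$, where $V$ is the sum of the summands $\Lambda_0$ of degree $1$, and likewise $\tilde F=\tilde V\oplus\tilde W$. Purity gives $\LL_M(W)+\LL_M(\tilde W)=O(E)$ and $\rk V=-\eul F+O(e)$. By the octahedral axiom, replacing $q^M\kappa$ with the composite $V\to F\to\tilde F\to\tilde V$ changes $\LL_M$ of the cone by $O(E)$. The cone of the composite consists of bars of lengths $M+w_j$. So its $\LL_M$ equals $2M\rk V-2\ex(\kappa)$.
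\end{proof}

\subsection{Background on Floer theory}
We use the classical construction of the Fukaya category of a symplectic Calabi-Yau four-manifold~\cite{Se,SS}. For a graded Lagrangian $K$, holomorphic discs and spheres have expected dimensions $-1$ and $-2$. So a generic compatible almost complex structure $J_K$ admits no non-constant ones. One counts modulo two the polygons that are holomorphic for a generic domain-dependent compatible structure equal to $J_K$ along the side lying on $K$. Then discs do not bubble, and spheres bubble only in codimension two. We need only tuples of Lagrangians in \emph{general position}, that is, pairwise transverse and without triple points. So the equation has no Hamiltonian term. We use the following standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item Let $CF(K,K')$ be the free $\Lambda_0$-module on $K\cap K'$, graded by~\eqref{eq:deg}. Counting polygons with weight $q^{\text{area}}$ gives operations
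\[
\m_d:CF(K_0,K_1)\otimes\cdots\otimes CF(K_{d-1},K_d)\to CF(K_0,K_d),\qquad d\ge1,
\]
of degree $2-d$, which satisfy the $A_\infty$ relations.
\item Let $\Gamma_t$ be generated by $H_t$, and transport the grading and $J_{\Gamma_0}$ by the flow. Count polygons whose last side lies on $\Gamma_r$, with $r$ moving from $s$ to $t$. Give them the weight $q^{\text{area}-\int H_r\,dr}$, the integral being taken along that side. This defines morphisms of $A_\infty$ modules
\[
\kappa_{s,t}:CF(\cdot,\Gamma_s)\otimes\Lambda\to CF(\cdot,\Gamma_t)\otimes\Lambda,
\]
with $\kappa_{t,t'}\kappa_{s,t}$ homotopic to $\kappa_{s,t'}$ and $\kappa_{s,s}$ homotopic to the identity. Let $M=|\int_s^t\max|H_r|\,dr|$. The exponents of $q$ in $\kappa_{s,t}$ are at least $-M$. They are non-negative if $(t-s)H_r\le0$ for $r$ between $s$ and $t$. The exponents in the homotopy from $\kappa_{t,s}\kappa_{s,t}$ to the identity are at least $-2M$.
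\end{enumerate}

The bounds in (F2) express the non-negativity of area; compare~\cite[Section~5.3]{FOOO} and~\cite{Fu,KiS}. To check the signs, take $K=\R^2\subset\C^2$ and $\Gamma_t=\{y=\nabla f_t(x)\}$. Then $h_t=-\dot f_t$, the degree is the Morse index of $f_t$, and a continuation strip from $x$ to $x'$ has exponent $f_t(x')-f_s(x)$.

\subsection{The derivative of the determinant}
\begin{lm}\label{lm:det}
Let $K$ be a graded Lagrangian transverse to $\Gamma_s$, to $\Gamma_t$, and to $\Gamma_r$ for almost every $r$. Suppose $c(r)=\#(K\cap\Gamma_r)$ is integrable. Then the continuation map from $CF(K,\Gamma_s)$ to $CF(K,\Gamma_t)$ satisfies
\[
\chi(\kappa_{s,t})=\int_s^t\sum_{x\in K\cap\Gamma_r}\sign(x)H_r(x)\,dr.
\]
\end{lm}
\begin{proof}
Both sides are additive under subdivision. Suppose first that $t$ is close to $s$, so the intersection points move in smooth families $x_r$. A change of the auxiliary almost complex structures on the strip is a $0$-equivalence and does not affect $\chi$. So we may take those for $\Gamma_t$ close to those for $\Gamma_s$. By Gromov compactness and the regularity of constant strips, there is $a>0$ independent of $t$ such that
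\[
\kappa_{s,t}(x_s)\equiv q^{-\int_s^tH_r(x_r)dr}x_t\pmod{q^a}.
\]
The formula follows from~\eqref{eq:deg}. Hence it holds on any interval of transverse times.

The set $B$ of non-transverse times is closed and null. Subdivide at the points of $\xi+\delta\Z$, which avoid $B$ for almost every $\xi\in[0,\delta]$. By Lemma~\ref{lm:alg}(a), the intervals that meet $B$ contribute at most $C\delta\sum c(r)$ to the left side, the sum being over subdivision points within $\delta$ of $B$. The average of this bound over $\xi$ is $C\int_{\dist(r,B)\le\delta}c(r)\,dr$. A multiple of the same integral bounds their contribution to the right side. It tends to zero with $\delta$.
\end{proof}

\subsection{Small polygons}
In the next lemma, the manifold and the Lagrangians have bounded geometry with respect to a metric $g$. That is, every ball of some fixed radius lies in a Darboux chart with bounded derivatives, in which each Lagrangian is empty or a single graph with bounded derivatives. Also, all almost complex structures $J$ satisfy $C^{-1}g\le\omega(\cdot,J\cdot)\le Cg$.

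\begin{lm}\label{lm:small}
For $\eta>0$ there are $\hbar,r_0>0$, depending only on $\eta$ and the above bounds, such that the following hold.
\begin{enumerate}
\item If $x\in K_0\cap K_1$ has angle at least $\eta$, then $\m_1(x)\equiv0\pmod{q^\hbar}$.
\item Suppose $K_0,K_1,K_2$ pass within distance $r<r_0$ of a point $p$, with pairwise angles at least $\eta$. Let $y\in K_0\cap K_1$, $x\in K_1\cap K_2$ and $x'\in K_0\cap K_2$ be the intersection points near $p$, and suppose $\deg x'=\deg y+\deg x$. Then modulo $q^\hbar$ we have $\m_2(y,x)\equiv q^ax'$ with $a=O(r^2)$, and $\m_2(y,z)\equiv0$ for every other generator $z\in K_1\cap K_2$.
\end{enumerate}
\end{lm}
\begin{proof}
Choose a ball $B$ of fixed small radius, centered at $x$ in case~(a) and at $p$ in case~(b). The Lagrangians meet $B$ in discs, any two of which meet once, and near $\partial B$ they are a definite distance apart.

A non-constant polygon $u$ that meets $\partial B$ has area at least some $\hbar>0$. This is the monotonicity lemma~\cite{Si}, whose proof allows $J$ to depend on the domain. Indeed, let $A(s)$ be the metric area of the part of $u$ within distance $s$ of a point of its image on $\partial B$. Since $u^*\omega$ dominates a multiple of the area form, the isoperimetric inequality for loops and for arcs with ends on one Lagrangian gives $A\le C(A')^2$. Thus $A(s)\ge cs^2$.

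By Stokes' theorem, a strip contained in $B$ has zero area. This proves~(a). Likewise, a triangle contained in $B$ has corners $y,x,x'$ and a fixed area $a=O(r^2)<\hbar$. It remains to count these triangles. Deform the three discs to the planes through $p$ parallel to their tangent planes, by interpolating generating functions, and deform $J$ to a constant structure. The preceding bounds persist, so no triangle in the count reaches $\partial B$. No breaking or bubbling can occur in $B$. Thus the count does not change. At the end, the only triangle is constant. It has index zero by the assumption on degrees. An element of the kernel of its linearized operator is itself a holomorphic triangle of zero area, and so vanishes. Hence the constant triangle is regular and the count is one.
\end{proof}

\section{An approximation theorem}\label{sec:approx}
Fix a rotation $I$ and an $I$-Hermitian metric $g$, and put $g_k=kg$. Let $\beta$ be a closed $I$-positive form. Let $\beta_k,\omega_k$ be closed $2$-forms such that
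\begin{equation}\label{eq:seq}
\begin{gathered}
\beta_k-\beta=O(1/k),\quad\omega_k-\omega=O(1/k)\quad\text{in every }C^r\text{ norm of }g,\\
k[\beta_k]\text{ is integral},\qquad[\beta_k]\cdot[\omega_k]=0.
\end{gathered}
\end{equation}
Hermitian line bundles with curvature $-2\pi\ii k\beta_k$ are asymptotically very ample in the sense of~\cite[Definition~2.1]{Au}. So by Donaldson's theorem~\cite{Don}, in the form~\cite[Theorem~1.1]{Au}, for large $k$ they have sections $s_k$ such that, in the norms of $g_k$,
\begin{equation}\label{eq:don}
|\nabla^rs_k|\le C_r,\qquad|\nabla^r\bar\partial s_k|\le C_rk^{-1/2},\qquad|s_k|+|\partial s_k|\ge c>0.
\end{equation}
The zero sets $Z_k$ have bounded geometry with respect to $g_k$. Their tangent planes are within $O(k^{-1/2})$ of $I$-complex lines, and $|s_k|$ is comparable to $\min(1,\dist(\cdot,Z_k))$.

\begin{tm}\label{tm:approx2}
For large $k$ there is a time-dependent vector field, of size $O(k^{-1/2})$ in every $C^r$ norm of $g_k$, whose flow takes $Z_k$ to an $\omega_k$-Lagrangian $T_k$. Moreover, $[T_k]=k\beta_k+d\vartheta_k$ for a current $\vartheta_k$ with uniformly bounded mass on unit balls of $g_k$.
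\end{tm}

Theorem~\ref{tm:approx1} is the case $\beta_k=\re\Omega$ and $\omega_k=\omega$, with the rotation determined by $\omega,\re\Omega,\im\Omega$.

\subsection{Preliminary lemmas}
Let $Q$ be a positive definite Hermitian quadratic form on $\C^2$. Regard an entire function $f$ as a section $s$ of the trivial bundle with norm $|s|=|f|e^{-Q}$. If $s$ and its covariant derivatives are bounded and $|s|+|\nabla s|\ge c>0$, we call its zero set a \emph{model curve of weight $Q$}.

Let $x_k\to x$ be points of $X$, and take normal coordinates for $g_k$ centered at $x_k$. By~\eqref{eq:don}, a subsequence of $Z_k$ converges smoothly on compact sets to a model curve in $(T_xX,I)$. Its weight is a universal multiple of $\beta_x(z,Iz)$.

\begin{lm}\label{lm:model}
A model curve is non-empty and connected. Model curves of weights $Q,Q'$ with $Q'-Q$ positive definite have discrete intersection.
\end{lm}
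\begin{proof}
Let $Z$ be the curve and consider
\[
\varphi=\log|f|-Q/2=\log|s|+Q/2.
\]
Where $|d\varphi|\le1$ we have $|\nabla s|\le C(1+|z|)|s|$, and hence $|s|\ge c'/(1+|z|)$. So for each $a$, the set $\{|d\varphi|\le1,\ \varphi\le a\}$ is compact in $\C^2\setminus Z$, and it is empty for very negative $a$. Thus Morse theory applies to a small perturbation of $\varphi$. Since $-\varphi$ is strictly plurisubharmonic, all critical points have index at least $2$. Therefore, for very negative $a$, every point and every path with ends on $Z$ can be deformed into $\{\varphi\le a\}$, keeping the ends fixed. This set lies in $\{|s|\le e^a\}$, which lies in a tubular neighborhood of $Z$. The first claim follows.

Two connected smooth curves with non-discrete intersection coincide. In that case $f'/f$ is entire and nowhere zero. Both $|s|$ and $|s'|$ are comparable to $\min(1,\dist(\cdot,Z))$, so $\log|f'/f|=Q'-Q+O(1)$. But a harmonic function cannot tend to $+\infty$ at infinity.
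\end{proof}

\begin{lm}\label{lm:coarse}
For every $R$ there is $R'$ such that the following holds for large $k$, with distances measured by $g_k$. The surface $Z_k$ meets every ball of radius $R'$, and two points of $Z_k$ at distance at most $R$ are joined in $Z_k$ by a path of length at most $R'$.
\end{lm}
\begin{proof}
Otherwise, center the coordinates at a sequence of counterexamples. The limit is a model curve that is empty or disconnected.
\end{proof}

\subsection{The Lagrangian correction}
\begin{proof}[Proof of Theorem~\ref{tm:approx2}]
We drop the subscript from $s_k$ and $Z_k$, write $\varpi=k\omega_k$, and use the norms of $g_k$. By~\eqref{eq:seq} and~\eqref{eq:don}, $\varpi|_Z$ is $O(k^{-1/2})$ with all derivatives. We must find a primitive of the same size, although the diameter of $Z$ grows with $k$.

Write $s^{-1}\nabla s=d\log|s|+2\pi\ii\,\vartheta$. The Poincar\'e-Lelong formula says
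\begin{equation}\label{eq:PL}
[Z]=k\beta_k+d\vartheta.
\end{equation}
Here $|\vartheta|\le C/|s|$, and $1/|s|$ has bounded integral on unit balls. Call a $3$-form \emph{small} if its norm is $O(k^{-1/2}/|s|)$. Recall that $\omega=\re\Xi$ with $\Xi$ of type $(2,0)$. The form $s^{-1}\nabla s\wedge k\Xi=s^{-1}\bar\partial s\wedge k\Xi$ is small, and its imaginary part is
\[
2\pi\vartheta\wedge k\omega+d\big(\log|s|\,k\im\Xi\big)-\log|s|\,d(k\im\Xi).
\]
The last term is small because $d(k\Xi)=O(k^{-1/2})$. So $\vartheta\wedge k\omega$ is the sum of a small form and an exact current. By~\eqref{eq:seq}, so is $\vartheta\wedge\varpi$. Next, since $\beta\wedge\omega=0$, the form $\beta_k\wedge\omega_k$ has a primitive of size $O(1/k)$ with respect to $g$. So $k\beta_k\wedge\varpi$ has a primitive of size $O(k^{-1/2})$ with respect to $g_k$. Multiplying~\eqref{eq:PL} by $\varpi$, we obtain a small form $\xi$ such that
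\begin{equation}\label{eq:div}
\int_Z\psi\,\varpi=\int_Xd\psi\wedge\xi,\qquad\psi\in C^\infty(X).
\end{equation}

Take a partition of unity $\{\psi_p\}$ with bounded derivatives, subordinate to unit balls with bounded overlap. Put
\[
m_p=\int_Z\psi_p\varpi,\qquad m_{pp'}=\int_X(\psi_{p'}d\psi_p-\psi_pd\psi_{p'})\wedge\xi.
\]
The numbers $m_{pp'}$ are antisymmetric, are $O(k^{-1/2})$, and vanish unless the two balls meet. By~\eqref{eq:div}, $m_p=\sum_{p'}m_{pp'}$. By Lemma~\ref{lm:coarse}, there are $2$-forms $\upsilon_p$ on $Z$ with integral one and bounded derivatives, supported at bounded distance from the support of $\psi_p$. Then
\[
\varpi|_Z=\sum_p(\psi_p\varpi|_Z-m_p\upsilon_p)+\frac12\sum_{p,p'}m_{pp'}(\upsilon_p-\upsilon_{p'}).
\]
Each summand has integral zero and is $O(k^{-1/2})$ with all derivatives. By Lemma~\ref{lm:coarse} again, it is supported in a ball of bounded radius for the intrinsic metric of $Z$. Cover this ball by a connected union of boundedly many coordinate discs and apply the Poincar\'e lemma with compact supports. This gives a primitive of size $O(k^{-1/2})$ supported in the union. The unions have bounded overlap. So $\varpi|_Z=d\eta$, with $\eta=O(k^{-1/2})$ in every $C^r$ norm.

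Extend $\eta$ to $X$ with the same bounds, using a tubular neighborhood. Moser's argument gives a flow of the required size whose time-one map $\Phi$ satisfies $\Phi^*\varpi=\varpi-d\eta$. So $T_k=\Phi(Z)$ is Lagrangian. Finally, $[T_k]-[Z]$ is the boundary of the trace of $Z$ under the flow, which has bounded mass on unit balls. Together with~\eqref{eq:PL}, this gives $\vartheta_k$.
\end{proof}

\subsection{Random translates}
Fix an embedding $(f_1,\dots,f_D):X\to\R^D$. For $v\in\R^D$, let $\psi_v$ be the time-one map of the Hamiltonian $\sum v_jf_j$ with respect to $\omega_k$. For each $x$, the map $v\mapsto\psi_v(x)$ is a submersion near $v=0$, uniformly in $x$ and $k$. Put $\delta=k^{-1/4}$. For $|v|\le\delta$, we call $T^v=\psi_v^{-1}(T_k)$ a \emph{translate} of $T_k$.

Translates have bounded geometry with respect to $g_k$, and their rescaled limits are model curves of the same weights as before. Their tangent planes tend uniformly to $I$-complex lines, and we grade them so that their phases tend to zero.

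Fix a smooth probability density $p$ supported in the unit ball of $\R^D$. A \emph{random translate} is one for which $v$ has density $\delta^{-D}p(v/\delta)$. By Sard's theorem, it is almost surely transverse to a given surface and disjoint from a given finite set. Below, $|U|$ denotes area with respect to $g$.

\begin{lm}\label{lm:crofton}
Let $\Gamma\subset X$ be a closed oriented surface, let $U\subset\Gamma$ be a Borel set and let $\eta>0$. For large $k$, uniformly in $\Gamma,U,\eta$,
\begin{gather*}
\E\sum_{x\in T^v\cap U}\sign x=k\int_U\beta+o(k)|U|,\\
\E\,\#\{x\in T^v\cap U\text{ of angle at most }\eta\}\le C\eta k\|\beta\|_{C^0}|U|.
\end{gather*}
The constant $C$ does not depend on $\beta$ or on the sequence $T_k$.
\end{lm}
\begin{proof}
We use the norms of $g$. A ball of radius $O(\delta)$ is covered by $O(k^2\delta^4)$ unit balls of $g_k$. So for a $2$-form $K$ supported in such a ball, Theorem~\ref{tm:approx2} gives
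\begin{equation}\label{eq:equi}
\int_{T_k}K=k\int_X\beta_k\wedge K+O\big(k^{1/2}\delta^4\|dK\|_{C^0}\big).
\end{equation}
Taking $K$ to be a bump function times $g(I\cdot,\cdot)$, we see that for large $k$ the area of $T_k$ in such a ball is at most $Ck\|\beta\|_{C^0}\delta^4$.

Let $x\in\Gamma$ and let $e_1,e_2$ be an oriented orthonormal basis of $T_x\Gamma$. Define a $2$-form on $X$ by
\[
K_x(y)=\int_{\{v\,:\,\psi_v(x)=y\}}\vol_g(\cdot,\cdot,d\psi_ve_1,d\psi_ve_2)\,\frac{\delta^{-D}p(v/\delta)}{\mathrm{Jac}(v)},
\]
where $\mathrm{Jac}$ is the Jacobian of the submersion $v\mapsto\psi_v(x)$. Apply the coarea formula to the projections of $\{(x,v):\psi_v(x)\in T_k\}$ to $\R^D$ and to $\Gamma\times T_k$. It shows that the expected signed count has density $\int_{T_k}K_x$ at $x$. The form $K_x$ is supported within $O(\delta)$ of $x$ and has $C^1$ norm $O(\delta^{-5})$. Also,
\[
\int_X\beta_k\wedge K_x=\E\,(\psi_v^*\beta_k)(e_1,e_2)=\beta(e_1,e_2)+O(\delta).
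\]
By~\eqref{eq:equi}, the density is $k\beta(e_1,e_2)+O(k^{3/4})$.

The density of points of angle at most $\eta$ is given by the same double integral, with the absolute value of the integrand, restricted to the locus where the angle is at most $\eta$. There the factor $\vol_g$ is $O(\eta)$ on $T_yT_k$. So the inner integral is at most $C\eta\delta^{-4}$, and the area bound completes the proof.
\end{proof}

Translates need not intersect each other positively. The next lemma says that the failure carries very little energy.

\begin{lm}\label{lm:torsion}
Let $T_k,T_k'$ be given by Theorem~\ref{tm:approx2} for forms $\beta,\beta'$ and the same $\omega_k$. Suppose $\beta'-\beta$ is $I$-positive. Then there are positive numbers $\tau_k=o(1/k)$ such that $q^{\tau_k}$ annihilates $H^2(CF(S,S'))$ for all transverse translates $S$ of $T_k$ and $S'$ of $T'_k$.
\end{lm}
\begin{proof}
We work with $g_k$ and $k\omega_k$. Fix $\tau>0$. We claim that for large $k$, every $p\in S\cap S'$ admits a radius $r$ and a Hamiltonian $H$ with the following properties. The set $S\cap S'$ does not meet $B(p,5r)\setminus B(p,r)$. The function $H$ is supported in $B(p,r)$ and $|H|\le\tau$. Its time-one map takes $S'$ to a Lagrangian that meets $S\cap B(p,r)$ only in transverse points of degree $1$.

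Suppose not, and center coordinates at a sequence of counterexamples. Along a subsequence, $S$ and $S'$ converge to model curves $Z$ and $Z'$ through $0$. By Lemma~\ref{lm:model}, for small $r$ they have no other common point in the ball of radius $6r$. If they are transverse at $0$, then $H=0$ works for large $k$.

Otherwise, choose holomorphic coordinates $(z,w)$ near $0$ in which $Z=\{w=0\}$ and the limiting symplectic form is $\re(dz\wedge dw)$. Then $Z'$ is the graph of $df$ for a harmonic function $f(z)$ with an isolated critical point at $0$. Choose Darboux coordinates for $k\omega_k$ that converge to these and in which $S=\{w=0\}$. Then $S'$ is the graph of $df_k$, with $f_k\to f$ smoothly. Let $\phi(z)$ be a cut-off function with small support, equal to one near $0$, and put
\[
\tilde f_k=f_k+\phi\cdot\big(f+\re(cz)-f_k\big).
\]
For small generic $c\in\C$ and large $k$, all critical points of $\tilde f_k$ lie in the interior of $\{\phi=1\}$ and are non-degenerate. There $\tilde f_k$ is harmonic, so they are saddles and have degree $1$. The Hamiltonian $f_k-\tilde f_k$, cut off in the $w$ direction, has the required properties. This contradiction proves the claim.

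By the Vitali covering lemma, there is a disjoint family of the balls $B(p,r)$ whose fivefold enlargements cover $S\cap S'$. Then the balls themselves cover $S\cap S'$. The sum of their Hamiltonians is bounded by $\tau$, and it takes $S'$ to a Lagrangian $S''$ with $CF^2(S,S'')=0$. With respect to $\omega_k$, the bound is $\tau/k$. By (F2), multiplication by $q^{2\tau/k}$ on $H^2(CF(S,S'))$ factors through $H^2(CF(S,S''))=0$. Since $\tau$ is arbitrary, the lemma follows.
\end{proof}

\section{The quantization theorem}\label{sec:quant}
Let $I$ be a rotation, let $\beta_+,\beta_-$ be closed $I$-positive forms, and put $\beta=\beta_++\beta_-$. Gradings refer to the form $\Theta$ determined by $I$ and $\beta$. For a graded Lagrangian $\Gamma$ and a $2$-form $\alpha$, let $\DD(\Gamma,\alpha)$ be the set of integers $i$ such that
\[
|\theta_\Gamma+(i-1)\pi|<\pi\quad\text{and}\quad(-1)^{i-1}\alpha|_\Gamma>0
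\]
hold simultaneously at some point of $\Gamma$. If $|\theta_\Gamma|<\pi/2$ and $\alpha|_\Gamma>0$ everywhere, then $\DD(\Gamma,\alpha)=\{1\}$.

\begin{tm}\label{tm:quant}
Let $(\Gamma_t,h_t)$ be a Hamiltonian path of graded Lagrangians generated by $H_t$. Let $M>\int_0^1\max|H_t|\,dt$ and $0=t_0<\dots<t_p=1$. Assume that $[\beta_+]$, $[\beta_-]$ and the Poincar\'e dual of $\Gamma_0$ are linearly independent. For every $\varepsilon>0$ there exist $N>0$, a field $\K=\mathbb F_2(u)$ of rational functions in finitely many variables, and, for each $\alpha\in\{\beta,\beta_+,\beta_-\}$, complexes $F^\alpha_0,\dots,F^\alpha_p$ with $M$-equivalences $\kappa^\alpha_{ij}$ from $F^\alpha_i$ to $F^\alpha_j$, such that the following hold.
\begin{enumerate}
\item On cohomology over $\Lambda$, we have $\kappa^\alpha_{jl}\kappa^\alpha_{ij}=\kappa^\alpha_{il}$ and $\kappa^\alpha_{ii}=1$. If $(t_j-t_i)H_t\le0$ for $t$ between $t_i$ and $t_j$, then $\kappa^\alpha_{ij}$ is defined over $\Lambda_0$.
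\item All matrix entries of the differentials and of the maps $\kappa_{ij}^\alpha$ are polynomials in $u$ with coefficients in the Novikov field of $\mathbb F_2$. Setting certain variables to zero turns $F^\beta_j$ into $F^{\beta_+}_j\oplus F^{\beta_-}_j$ and $\kappa^\beta_{ij}$ into $\kappa^{\beta_+}_{ij}\oplus\kappa^{\beta_-}_{ij}$.
\item $\big|\chi(\kappa^\alpha_{ij})-N\int_{t_i}^{t_j}\!\int_{\Gamma_t}h_t\,\alpha\,dt\big|\le\varepsilon N$.
\item $F^\alpha_j$ is $\varepsilon N$-concentrated in $\DD(\Gamma_{t_j},\alpha)$.
\end{enumerate}
\end{tm}

Observe that setting some of the variables in a polynomial as in~(b) equal to $0$ or $1$ cannot decrease its valuation.

The construction has four parameters, chosen in the following order: a large integer $A$, a large integer $k$, a small length $r$, and a large integer $\nu$. We put $\eta=1/A$ and $N=A\nu k$. Constants denoted by $C$ or $c$ are independent of all four.

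\subsection{The test Lagrangians}
Choose closed forms $\beta_{\pm,k}=\beta_\pm+O(1/k)$ such that $k[\beta_{\pm,k}]$ is integral. By the independence assumption, there are two closed $2$-forms that vanish on $\Gamma_0$ and whose pairings with $\beta_+,\beta_-$ form the identity matrix. Adding multiples of size $O(1/k)$ of these to $\omega$, we obtain $\omega_k$ with
\[
[\omega_k]\cdot[\beta_{\pm,k}]=0,\qquad\omega_k|_{\Gamma_0}=0.
\]
Let $\Gamma'_t$ be the image of $\Gamma_0$ under the flow of $H_t$ with respect to $\omega_k$. It converges smoothly to $\Gamma_t$ as $k\to\infty$, uniformly in $t$. All Floer theory in this section refers to $\omega_k$.

Call $a\in\{1,\dots,2A\}$ a \emph{level}. Put $\beta_a=\beta_+$ for odd $a$ and $\beta_a=\beta_-$ for even $a$. Fix an integer $m$ such that $m\beta_+-\beta_-$ and $m\beta_--\beta_+$ are $I$-positive. Then $m^{a'}\beta_{a'}-m^a\beta_a$ is $I$-positive whenever $a<a'$. For each level $a$, apply Theorem~\ref{tm:approx2} to $m^a\beta_{a,k}$, and take $\nu/m^a$ independent random translates of the resulting Lagrangian. Here $\nu$ is a multiple of $m^{2A}$. We call all these translates \emph{test Lagrangians}, and write $S<S'$ if $S$ has lower level than $S'$.

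Partition each $\Gamma'_{t_j}$ into finitely many \emph{cells} of positive area and of $g$-diameter at most $r$. Call an intersection point with a test Lagrangian \emph{good} if its angle exceeds $\eta$, and \emph{bad} otherwise. By Lemma~\ref{lm:crofton} and the law of large numbers, for large $k$ and then large $\nu$ we can choose the test Lagrangians so that the following hold for every level $a$ and every cell $U$.
\begin{enumerate}[label=(T\arabic*)]
\item The test Lagrangians of level $a$ meet $U$ in at most $C\nu k|U|$ points, of which at most $C\eta\nu k|U|$ are bad.
\item The signed count of the good points among these is within $C\eta\nu k|U|$ of $\nu k\int_U\beta_a$.
\item For all $i,j$, the sum over test Lagrangians $S$ of level $a$ of
\[
\int_{t_i}^{t_j}\sum_{x\in S\cap\Gamma'_t}\sign(x)H_t(x)\,dt
\]
is within $\varepsilon\nu k/2$ of $\nu k\int_{t_i}^{t_j}\!\int_{\Gamma_t}h_t\beta_a\,dt$.
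\item The test Lagrangians together with any one $\Gamma'_{t_j}$ are in general position. Each of them satisfies the hypotheses of Lemma~\ref{lm:det} for the path $\Gamma'_t$.
\end{enumerate}
Indeed, (T1)--(T3) concern finitely many sums of independent integrable random variables, and (T4) holds almost surely by Lemma~\ref{lm:crofton} and Fubini's theorem.

We choose $J_{\Gamma_0}$ and the structures $J_S$ close to one fixed almost complex structure. The structures $J_{\Gamma'_t}$ are then bounded independently of the four parameters, and we choose the domain-dependent structures to be so as well. Thus Lemma~\ref{lm:small} applies to $k\omega_k$ and $g_k$ with constants independent of $k,r,\nu$. In terms of $\omega_k$, its energy threshold is $\hbar/k$.

\subsection{A generic twisted complex}
By Lemma~\ref{lm:torsion}, there is $\rho=o(1/k)$, positive and independent of $r$ and $\nu$, such that $q^{\rho/2}$ annihilates $H^2(CF(S,S'))$ whenever $S<S'$. Let $Y_{SS'}$ be the set of degree one generators $y$ of $CF(S,S')$ such that $\m_1(y)\equiv0\pmod{q^{2\rho}}$. Introduce a variable $u_y$ for each such $y$. Call $u_y$ \emph{mixed} if the levels of $S$ and $S'$ have different parity.

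\begin{lm}\label{lm:MC}
There are elements $b_{SS'}\in CF^1(S,S')$ for $S<S'$, polynomial in $u$, such that $b=\sum b_{SS'}$ satisfies $\sum_{d\ge1}\m_d(b,\dots,b)=0$ and
\begin{equation}\label{eq:b}
b_{SS'}\equiv q^\rho\sum_{y\in Y_{SS'}}u_yy\pmod{q^{3\rho/2}}.
\end{equation}
When the mixed variables are set to zero, $b_{SS'}$ vanishes for all $S,S'$ whose levels have different parity.
\end{lm}
\begin{proof}
Work first with the ground field $\mathbb F_2$. The cocycles in $CF^2(S,S')$ form a free module. So there is a linear map $P$ from them to $q^{-\rho/2}CF^1(S,S')$ with $\m_1P=1$. Extend $P$ to polynomials in $u$ coefficientwise.

We use induction on the difference of levels. Let $b^0_{SS'}$ be the right side of~\eqref{eq:b}, and put
\[
o_{SS'}=\m_1(b^0_{SS'})+\sum_{d\ge2}\ \sum_{S=S_0<\dots<S_d=S'}\m_d(b_{S_0S_1},\dots,b_{S_{d-1}S_d}).
\]
By the $A_\infty$ relations and the equations already solved, $o_{SS'}$ is a cocycle. It is divisible by $q^{2\rho}$. So $b_{SS'}=b^0_{SS'}+P(o_{SS'})$ solves the equation for $(S,S')$ and satisfies~\eqref{eq:b}. The last claim follows by the same induction, since a chain joining levels of different parity has a step joining levels of different parity.
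\end{proof}

Define
\[
F^\beta_j=\bigoplus_SCF(S,\Gamma'_{t_j}),\qquad dx=\m_1(x)+\m_2(b,x)+\m_3(b,b,x)+\cdots,
\]
and define $\kappa^\beta_{ij}$ by inserting $b$ in the same way in the module morphism $\kappa_{t_i,t_j}$. The sums are finite because there are finitely many levels. When the mixed variables are set to zero, these complexes and maps split according to the parity of the level. We define $F^{\beta_+}_j,\kappa^{\beta_+}_{ij}$ to be the odd summands and $F^{\beta_-}_j,\kappa^{\beta_-}_{ij}$ to be the even ones.

\subsection{Cancellation and proof}
\begin{proof}[Proof of Theorem~\ref{tm:quant}]
By (F2), the maps $\kappa^\alpha_{ij}$ are $M$-equivalences and satisfy~(a). Part~(b) holds by construction. The maps preserve the filtration by level, and on the graded pieces they are sums of the continuation maps for single test Lagrangians. So~(c) follows from Lemma~\ref{lm:det} and (T3).

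It remains to prove~(d). Fix $j$ and $\alpha$, and write $\Gamma'=\Gamma'_{t_j}$ and $\DD=\DD(\Gamma_{t_j},\alpha)$. We consider only the levels that occur in $F^\alpha_j$. Over any interval of these levels,
\begin{equation}\label{eq:sum}
\sum_a\beta_a=A'\alpha+O(1)\quad\text{for some }0\le A'\le A.
\end{equation}

\emph{Step 1: a matching.} At a good point, the numbers $\phi_1,\phi_2$ in~\eqref{eq:deg} lie in $[c\eta,\pi-c\eta]$. The phases of the test Lagrangians tend to zero. So for large $k$, a good point $x$ of degree $i$ satisfies
\begin{equation}\label{eq:good}
|\theta_{\Gamma'}(x)+(i-1)\pi|\le\pi-c\eta.
\end{equation}
Hence for small $r$, the good points in a cell $U$ have at most two degrees, say $i$ and $i+1$. Let $c^a_i$ and $c^a_{i+1}$ be the numbers of these at level $a$. Join each good point of degree $i$ in $U$ to every good point of degree $i+1$ and lower level in $U$. Choose a maximum matching in this bipartite graph. By the deficiency form of Hall's theorem, the numbers of unmatched points of degrees $i$ and $i+1$ are at most the positive parts of
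\begin{equation}\label{eq:hall}
\max_l\Big(\sum_{a\le l}c^a_i-\sum_{a<l}c^a_{i+1}\Big)\quad\text{and}\quad\max_l\Big(\sum_{a\ge l}c^a_{i+1}-\sum_{a>l}c^a_i\Big)
\end{equation}
respectively.

Suppose $U$ contains a good point of degree $i$, and $i\notin\DD$. By~\eqref{eq:good} and the definition of $\DD$, we have $(-1)^{i-1}\alpha\le0$ at the corresponding point of $\Gamma_{t_j}$. So for large $k$ and small $r$,
\[
(-1)^{i-1}\int_U\alpha\le\eta|U|.
\]
On the other hand, (T2) gives
\[
c^a_i-c^a_{i+1}\le(-1)^{i-1}\nu k\int_U\beta_a+C\eta\nu k|U|.
\]
Sum over $a\le l$, and use~\eqref{eq:sum}, (T1) and $A\eta=1$. We find that the first number in~\eqref{eq:hall} is at most $C\nu k|U|$. In the same way, if $i+1\notin\DD$, at most $C\nu k|U|$ good points of degree $i+1$ are unmatched. By (T1), the number of bad points in $U$ is also at most $C\nu k|U|$.

Summing over cells, the number of unmatched generators with degree outside $\DD$ is at most $CN|\Gamma'|/A$. We choose $A$ so that this is less than $\varepsilon N$.

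\emph{Step 2: the leading term of the differential.} Let $x\in S\cap\Gamma'$ and $x'\in S'\cap\Gamma'$ be matched, with $\deg x'=\deg x+1$ and $S'<S$. The tangent planes $T_xS$ and $T_{x'}S'$ both make an angle greater than $\eta$ with $\Gamma'$, and they give different degrees. The degree is locally constant among transverse planes, so these two planes are at distance at least $c\eta$ in the Grassmannian. Both tend to $I$-complex lines as $k\to\infty$. Hence the angle between them is at least a fixed multiple of $\eta$, and $S'$ meets $S$ near $x$ in a point $y=y(x)$ of degree $1$.

Take $k$ so large that $2\rho\le\hbar/k$, where $\hbar$ is given by Lemma~\ref{lm:small} for this angle. By part~(a) of that lemma, $y\in Y_{S'S}$ and $\m_1(x)\equiv0\pmod{q^{2\rho}}$. Take $r$ so small that part~(b) applies with area less than $\rho/2$. Then modulo $q^{2\rho}$, the operation $\m_2(y,\cdot)$ sends $x$ to $q^{a(x)}x'$ with $a(x)<\rho/2$, and sends all other generators to zero.

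Set $u_y=1$ if $y=y(x)$ for a matched pair, and $u_y=0$ otherwise. By~\eqref{eq:b}, the specialized differential satisfies
\begin{equation}\label{eq:lead}
dx\equiv q^{\rho+a(x)}x'\pmod{q^{3\rho/2}}
\end{equation}
for every matched pair.

\emph{Step 3: short bars.} Let $R_i$ be the number of matched pairs of degrees $i,i+1$, over all cells. By~\eqref{eq:lead}, the corresponding $R_i\times R_i$ minor of the specialized differential has valuation at most $2\rho R_i$. The same bound therefore holds before specialization. So $F^\alpha_j$ has $R_i$ bars from degree $i$ to degree $i+1$ of total length at most $2\rho R_i$. Split off these bars for all $i$. By (T1), their total length is at most $C\rho N|\Gamma'|$, which is less than $\varepsilon N$ for large $k$. In each degree, the rank of the remaining summand equals the number of unmatched generators. So~(d) follows from Step~1.
\end{proof}

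\section{Proofs of the main theorems}\label{sec:pfs}
\subsection{A lower bound for length}
\begin{pr}\label{pr:split}
Let $I$ be a rotation, let $\beta_\pm$ be closed $I$-positive forms, and let $\beta=\beta_++\beta_-$. Let $\gamma=(\Gamma_t,h_t)$ be a Hamiltonian path. Suppose $\beta$ is positive on every $\Gamma_t$, and $\beta_\pm$ are positive on $\Gamma_0$ and $\Gamma_1$. Then
\[
|\CC_{\beta_+-\beta_-}(\gamma)|\le\int_0^1\!\!\int_{\Gamma_t}|h_t|\,\beta\,dt.
\]
\end{pr}
\begin{proof}
We have $\beta_+-\beta_-=2\beta_+-\beta$, and the roles of $\beta_\pm$ are symmetric. So it suffices to prove
\begin{equation}\label{eq:goal}
\CC_{\beta_+}(\gamma)\le\int_0^1\!\!\int_{\Gamma_t}\max(h_t,0)\,\beta\,dt.
\end{equation}

We make two reductions, using that positivity is an open condition. First, the harmonic anti-self-dual forms of an $I$-Hermitian metric are closed and $I$-invariant, and $b^-\ge3$. Adding arbitrarily small such forms to $\beta_\pm$, we may assume the independence hypothesis of Theorem~\ref{tm:quant}.

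Second, let $H_t$ generate $\gamma$, and put $H^\pm=\frac12(H\pm\sqrt{H^2+c^2})$ with $c>0$. Divide $[0,1]$ into $p$ equal intervals, and use the Hamiltonians $2H^+$ and $2H^-$ alternately on them. As $p\to\infty$, the resulting flows converge smoothly to the flow of $H$, uniformly in $t$. So for large $p$ the new paths satisfy the hypotheses. Both sides of~\eqref{eq:goal} converge to their values for $\gamma$ as $p\to\infty$ and then $c\to0$. After reparametrizing time, we may thus assume that $H$ is smooth and has a fixed sign on each interval $[t_{j-1},t_j]$ of a partition.

Grade $\Gamma_t$ so that $|\theta_{\Gamma_t}|<\pi/2$, and apply Theorem~\ref{tm:quant}. All the complexes $F^\beta_j$ are $\varepsilon N$-pure, and so are $F^{\beta_\pm}_0$ and $F^{\beta_\pm}_p$. The implied constants below depend only on $M$ and $p$.

If $H\le0$ on $[t_{j-1},t_j]$, then $\kappa^\beta_{j-1,j}$ is defined over $\Lambda_0$ and has expansion zero. If $H\ge0$, its inverse on cohomology is defined over $\Lambda_0$, so all its exponents are non-positive. By Lemma~\ref{lm:alg}(b), its expansion is then $\chi(\kappa^\beta_{j-1,j})+O(\varepsilon N)$. Subadditivity and Theorem~\ref{tm:quant}(c) give
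\begin{equation}\label{eq:upper}
\ex(\kappa^\beta_{0p})\le N\int_0^1\!\!\int_{\Gamma_t}\max(h_t,0)\,\beta\,dt+O(\varepsilon N).
\end{equation}

Next, specialization does not decrease the valuations of minors. So by~\eqref{eq:LM} and Theorem~\ref{tm:quant}(b),
\[
\LL_M\big(\cone(q^M\kappa^\beta_{0p})\big)\le\LL_M\big(\cone(q^M\kappa^{\beta_+}_{0p})\big)+\LL_M\big(\cone(q^M\kappa^{\beta_-}_{0p})\big).
\]
These cones involve only the complexes at the two endpoints, which are pure. Since Euler characteristics add, Lemma~\ref{lm:alg}(d) gives
\begin{equation}\label{eq:semi}
\ex(\kappa^{\beta_+}_{0p})+\ex(\kappa^{\beta_-}_{0p})\le\ex(\kappa^\beta_{0p})+O(\varepsilon N).
\end{equation}

Finally, $\ex(\kappa^{\beta_-}_{0p})\ge0$, and by Lemma~\ref{lm:alg}(b) and Theorem~\ref{tm:quant}(c),
\begin{equation}\label{eq:lower}
\ex(\kappa^{\beta_+}_{0p})\ge\chi(\kappa^{\beta_+}_{0p})-O(\varepsilon N)\ge N\CC_{\beta_+}(\gamma)-O(\varepsilon N).
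\end{equation}
Combine~\eqref{eq:upper}, \eqref{eq:semi} and~\eqref{eq:lower}, divide by $N$, and let $\varepsilon\to0$ to obtain~\eqref{eq:goal}.
\end{proof}

\subsection{Non-degeneracy of the path metric}
In this subsection, duality refers to the K\"ahler metric. The forms $\omega,\re\Omega,\im\Omega$ span the self-dual forms at each point. Since $b^+=3$, they are also a basis of the harmonic self-dual forms.

\begin{lm}\label{lm:sigma}
For each $x\in X$ there is a closed $2$-form $\sigma_0$, orthogonal to $\omega$ and $\im\Omega$, whose anti-self-dual part $\sigma_0^-$ does not vanish at $x$.
\end{lm}
\begin{proof}
Let $\mathcal G$ be the Green operator of the Hodge Laplacian. For a function $f$, the exact form $\sigma_0=2dd^*\mathcal G(f\re\Omega)$ has self-dual part $(f-c)\re\Omega$ for a constant $c$. So it is orthogonal to $\omega$ and $\im\Omega$. The map $f\mapsto\sigma_0^-$ is a pseudodifferential operator of order zero with principal symbol $2|\xi|^{-2}(\xi\wedge i_\xi\re\Omega)^-$. The symbol does not vanish, because a non-zero decomposable form is not self-dual. So a rapidly oscillating $f$ gives $\sigma_0^-(x)\ne0$.
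\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:est}]
By Lemma~\ref{lm:sigma} and a fixed partition of unity, we may assume that $\lambda$ is supported in a ball on whose closure $\sigma_0^-$ does not vanish. Write $d\lambda=\omega\wedge\xi$ for a $1$-form $\xi$, and put $\sigma=d\xi$. Then $\sigma$ is closed, orthogonal to $\omega$, and supported in the same ball. Also $\|\sigma\|_{C^0}\le C\|\lambda\|_{C^2}$. By the formulas of Cartan and Stokes,
\[
\frac d{dt}\int_{\Gamma_t}\lambda=\int_{\Gamma_t}dh_t\wedge\xi=-\int_{\Gamma_t}h_t\,\sigma.
\]
So we must bound $\CC_\sigma(\gamma)$. By scaling, we may assume that $\|\lambda\|_{C^2}$ is a small constant depending only on $(X,\omega,\Omega)$.

Let $\sigma'$ be either $\sigma_0$ or $\sigma_0+\sigma$, and define
\[
\zeta=\im\Omega-\frac{\im\Omega\wedge\sigma'}{\sigma_0^-\wedge\sigma'}\,\sigma_0^-.
\]
The numerator is small and supported in the ball, where the denominator is bounded away from zero. So $\zeta$, extended by $\im\Omega$ outside the ball, is smooth and has positive square. It is orthogonal to $\omega$, $\re\Omega$ and $\sigma'$. By Section~\ref{ss:rot}, there is a rotation $I$ for which $\re\Omega$ is $I$-positive and $\sigma'$ is $I$-invariant.

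On an $\epsilon$-positive Lagrangian, $\re\Omega$ is at least a fixed multiple of $\epsilon$ times the area form. So for a small constant $c>0$, the forms
\[
\beta_\pm=\tfrac12(\re\Omega\pm c\epsilon\sigma')
\]
are $I$-positive, and are positive on $\Gamma_0$ and $\Gamma_1$. Proposition~\ref{pr:split} gives
\[
|\CC_{\sigma'}(\gamma)|\le\frac1{c\epsilon}\int_0^1\!\!\int_{\Gamma_t}|h_t|\,\re\Omega\,dt.
\]
The theorem follows, since $\CC_\sigma=\CC_{\sigma_0+\sigma}-\CC_{\sigma_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:pm}]
Let $\Gamma_0\ne\Gamma_1$ be in $\OO$. By compactness, both are $\epsilon$-positive for some $\epsilon\in(0,1]$. Choose a $2$-form $\lambda$ with $\int_{\Gamma_1}\lambda-\int_{\Gamma_0}\lambda=1$. The number $V=\int_\Gamma\re\Omega$ is the same for all $\Gamma\in\OO$. By Theorem~\ref{tm:est} and the Cauchy-Schwarz inequality, every path $\gamma$ in $\OO$ from $\Gamma_0$ to $\Gamma_1$ satisfies
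\[
\ell(\gamma)\ge\frac{\epsilon}{C\|\lambda\|_{C^2}V^{1/2}}>0.\qedhere
\]
\end{proof}

\subsection{Special Lagrangians are global minima}
\begin{proof}[Proof of Theorem~\ref{tm:min}]
Put $\Theta=-\ii e^{-\ii\theta_0}\Omega$, so $\re\Theta=\alpha$. Let $I$ be the rotation determined by $\omega,\re\Theta,\im\Theta$. The class $[\alpha]$ and the Poincar\'e dual of $\Gamma_0$ are independent, since only the latter pairs non-trivially with $\im\Theta$. As $b^-\ge3$, there is a small harmonic anti-self-dual form $\sigma$ whose class is independent of both. So Theorem~\ref{tm:quant} applies to $\beta_\pm=\frac12\alpha\pm\sigma$, with $\beta=\alpha$ and $p=1$. We grade $\Gamma_0$ by $-\pi/2$.

Since $\alpha$ vanishes on $\Gamma_0$, we have $\DD(\Gamma_0,\alpha)=\emptyset$. The grading $\theta'=\theta-\theta_0-\pi/2$ of $\Gamma_1$ takes values in $[-3\pi/2,\pi/2]$, and $\alpha|_{\Gamma_1}$ has the sign of $\cos\theta'$. So $i\in\DD(\Gamma_1,\alpha)$ implies that $|\theta'+(i-1)\pi|<\pi/2$ somewhere, and hence $i\in\{1,2\}$. By Theorem~\ref{tm:quant}(c),(d) and Lemma~\ref{lm:alg}(c),
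\[
N\CC_\alpha(\gamma)\ge\chi(\kappa^\alpha_{01})-\varepsilon N\ge-O\big((1+M)\varepsilon N\big).
\]
Dividing by $N$ and letting $\varepsilon\to0$ gives $\CC_\alpha(\gamma)\ge0$.

If $\Gamma_0\in\OO$, the condition on the phase holds for every path in $\OO$ starting at $\Gamma_0$. Applying the inequality to a loop and to its reverse shows that $\CC_\alpha$ vanishes on loops. So it defines a function on $\OO$, which is minimized at $\Gamma_0$. Any other special Lagrangian in $\OO$ has the same phase, because it is homologous to $\Gamma_0$. So it is a global minimum by the same argument. Conversely, $\alpha$ has integral zero on every $\Gamma\in\OO$. So at a minimum $\Gamma$ we have $\int_\Gamma h\,\alpha=0$ for all functions $h$, and $\Gamma$ is special Lagrangian.
\end{proof}

\end{document}
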